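# Removing the fold: Lefschetz fibrations on closed 4-manifolds, orientable or not

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baykur and Morgan proved that every closed nonorientable 4-manifold $X$ has a broken Lefschetz fibration over $S^2$ with at most one fold circle. We determine when no fold is needed. Such an $X$ has a Lefschetz fibration of genus at least three if and only if $b_2(X)>0$ and $w_2(X)$ has a twisted integral lift. The same proof shows that a closed oriented 4-manifold has an achiral Lefschetz fibration over $S^2$ of genus at least two if and only if its intersection form is indefinite.

## 1. Introduction

Throughout, $X$ is a closed, connected, smooth 4-manifold, $b_2$ is its rational second Betti number, and $\mathbb Z^w$ is its orientation local system.

A *Lefschetz fibration* is a map onto a surface, with connected fibers, whose critical points have the local model $(z,w)\mapsto zw$. A *pencil* may also have base points, with model $(z,w)\mapsto z/w$. As in [BM], no orientation condition is imposed on the charts. On an oriented manifold these are therefore the **achiral** fibrations and pencils. Critical values can always be made distinct by a small perturbation, so we do not insist on this.

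### Previous results

Baykur and Morgan [BM, Theorem 1] proved that every generic map from a nonorientable $X$ to $S^2$ is homotopic to a simplified *broken* Lefschetz fibration, in which one circle of fold singularities is allowed. They also showed that certain connected sums of copies of $\mathbb{RP}^4$ and $S^1\tilde\times S^3$ have no Lefschetz fibration. Hayano [Hay] recently gave another example. Both arguments apply the Gompf–Stipsicz obstruction for definite manifolds [GS, Theorem 8.4.13] to the orientation cover. Miller and Ozbagci [MO], extending a theorem of Harer, constructed Lefschetz fibrations over the disc on nonorientable 2-handlebodies. I know of no general existence theorem without folds for closed nonorientable manifolds.

For oriented $X$, broken fibrations always exist [GK], and symplectic manifolds have pencils [D]. The best general result without folds that I know is due to Etnyre and Fuller [EF]: $X$ has an achiral Lefschetz fibration *after surgery on a circle*. For simply connected $X$ they obtain one on $X\#(S^2\times S^2)$.

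### New results

Say that $w_2(X)$ *lifts* if it is the mod 2 reduction of a class in $H^2(X;\mathbb Z^w)$.

**Theorem A.** *The following are equivalent.*

1. *$X$ has a Lefschetz fibration over $S^2$ whose fiber has nonzero Euler characteristic.*
2. *$X$ has Lefschetz fibrations over $S^2$ of arbitrarily large genus.*
3. *$w_2(X)$ lifts, and some $a\in H^2(X;\mathbb Z)$ of infinite order satisfies $a^2=0$.*

*If these hold, then for every such $a$ and all sufficiently large $k$ there is a Lefschetz fibration $f\colon X\to S^2$ with $f^*[S^2]=4ka$.*

Here $[S^2]$ is the generator of $H^2(S^2;\mathbb Z)$.

**Corollary B.** *Let $X$ be nonorientable. If $b_2(X)>0$, then $X$ has a Lefschetz fibration over $S^2$ if and only if it has a pencil, if and only if $w_2(X)$ lifts. If $b_2(X)=0$, every Lefschetz fibration $X\to S^2$ has Klein bottle fibers.*

Fibrations with Klein bottle fibers are classified in [BM, Theorem 3]. Corollary B thus decides, for every other nonorientable manifold, whether the fold in the Baykur–Morgan theorem is needed.

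**Corollary C.** *An oriented $X$ has an achiral Lefschetz fibration over $S^2$ of genus at least two if and only if its intersection form is indefinite.*

This removes the surgery from the Etnyre–Fuller theorem for all indefinite manifolds, with any fundamental group.

Unlike the theorem with folds, Theorem A does not prescribe the homotopy class of $f$. It prescribes $f^*[S^2]$ up to a large multiple.

### Method

As in [EF, GK], we glue two pieces along matching open books. In Gay and Kirby's construction, attaching a 1-handle to the concave piece creates a fold. We attach it instead by using up two base points (Lemma 3). The neighborhood of a surface supplies arbitrarily many base points *without changing its boundary open book* (Lemma 4). To match the open books we prove a filling theorem that needs no orientation (Proposition 2).

## 2. Necessity, and the corollaries

Let $f$ be a Lefschetz fibration or pencil on $X$ over $S^2$. Off a finite set, $\kappa=\ker df$ is a plane bundle and $TX\cong\kappa\oplus f^*TS^2$. Deleting finitely many points from a 4-manifold does not change $H^2$. So the Euler class $e(\kappa)$ lies in $H^2(X;\mathbb Z^w)$, and it reduces to $w_2(\kappa)=w_2(X)$.

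If $f$ is a fibration with fiber $F$, then $a=f^*[S^2]$ satisfies
$$a^2=0,\qquad \langle e(\kappa)\,a,[X]\rangle=\chi(F).$$
This proves (1)⇒(3). The implication (2)⇒(1) is trivial.

The corollaries follow from Theorem A and these remarks. If $X$ is nonorientable, then $H^4(X;\mathbb Z)=\mathbb Z/2$, so $(2a)^2=0$ for every $a$. Also, the fiber is nonorientable, since $\pi_1(F)\to\pi_1(X)$ is onto. If $X$ is oriented, $w_2(X)$ always lifts, and a unimodular form has a nonzero isotropic vector exactly when it is indefinite [GS].

**Examples.** Connected sums of copies of $\mathbb{RP}^4$ and $S^1\tilde\times S^3$ have $w_2=0$. Hence all the counterexamples of [BM] acquire Lefschetz fibrations after one connected sum with $\mathbb{CP}^2$.

In contrast, $(\mathbb{RP}^2\times\mathbb{RP}^2)\#Z$ has no Lefschetz fibration over $S^2$ and no pencil, for any closed $Z$. Let $\alpha$ be the mod 2 generator of $H^1$ of the first factor. Then $w_2\alpha^2\neq0$, and $\alpha^2$ is the reduction of an integral torsion class. A lift of $w_2$ would pair with this torsion class to give an odd integer, which is impossible.

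The rest of the paper proves (3)⇒(2) and the last assertion of Theorem A.

## 3. Open books and handles

Write $S^2=\hat{\mathbb C}=D\cup D'$, where $D$ is a closed disc about $0$ and $D'$ is the complementary disc.

An *open book* on a closed 3-manifold $Y$ consists of a link $B$, the binding, and a fibration $\theta\colon Y\setminus B\to S^1$ which is the angular coordinate in a neighborhood $B\times D$. We write $(P,\phi)$ for its page and monodromy. Neither $Y$ nor $P$ need be orientable.

Suppose $Y=\partial M$. The following handles on $M$ are called *adapted*.

* A 1-handle of the form $(\text{band})\times D$, attached along two intervals of $B$ times $D$. It adds a band to $P$ and extends $\phi$ by the identity. Every 1-handle is isotopic to an adapted one.
* A 2-handle attached along a two-sided simple closed curve in a page, with framing $\pm1$ relative to the page. It composes $\phi$ with a Dehn twist. Its dual handle is also adapted.

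A Lefschetz fibration over $D$ with bounded fiber $P$ is the same as $P\times D$ with adapted 2-handles attached [GS, MO].

A *stabilization* is a finite sequence of moves of the following kind: attach an adapted 1-handle, then an adapted 2-handle whose curve crosses the new band once. The two handles cancel. The effect on the open book is to plumb a Hopf band, of either sign, inside a ball of $Y$.

We use three known theorems.

* **(GG)** Any two open books on $S^3$ have isotopic stabilizations [GG, Theorem 1]. In particular, every open book on $S^3$ has a stabilization which bounds a Lefschetz fibration $B^4\to D$.
* **(LP)** Every diffeomorphism between the boundaries of two 4-dimensional 1-handlebodies, orientable or not, extends over the handlebodies [LP; MN, Theorem 3.1].
* **(CH)** (Clebsch–Hurwitz; see [F, §1].) Up to conjugation, the braid group acts transitively on sequences of $2d-2$ transpositions which generate $S_d$ and have product $1$.

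### The plane bundle of an open book

Let $\Theta=\rho e^{i\theta}\colon Y\to\mathbb C$, where $\rho$ is positive off $B$ and is the radial coordinate near $B$. The map
$$Y\times\mathbb R\to\mathbb C,\qquad (y,t)\mapsto e^t\Theta(y)\tag{3.1}$$
is a submersion. It is the model for a Lefschetz fibration over a disc near its boundary. We write $\kappa$ for its kernel along $Y$. Off $B$, the bundle $\kappa$ projects isomorphically onto the tangent planes of the pages.

The map (3.1) on a collar extends over adapted handles, with one Lefschetz critical point in each 2-handle. The tangent field of the attaching curve extends to a nowhere zero section of the kernel over the 2-handle minus that point. In the model $zw$, this section is $(iz,-iw)$.

### Putting a link on a page

The next lemma is a version of Harer's trick, using arc presentations [C] and baskets [R].

**Lemma 1.** *Let $K$ be a link in a connected 3-manifold $Y$ with an open book. After stabilization, $K$ is isotopic into a page, so that each component runs along the core of a band which the rest of $K$ misses.*

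*Proof.* Write $P$ as a square with coordinates $(x,r)\in[0,1]^2$, with bands attached along $r=1$. Isotope $K$ into a neighborhood $P\times[0,1]$ of a page. This is possible because the complement is a handlebody. Call the last coordinate the height. Arrange that over the bands, $K$ consists of horizontal arcs at distinct heights.

Project the rest of $K$ along $r$. By a planar isotopy, make this diagram a union of horizontal and vertical segments in general position, with the vertical segment nearer to $r=0$ at every crossing. Push the vertical segments to $r=0$. Now $K$ consists of vertical segments in $\partial P\times[0,1]$ and properly embedded arcs $\alpha_i\times\{t_i\}$, with $t_1>t_2>\dots>0$.

Plumb Hopf bands to $P\times\{0\}$ along $\alpha_1,\alpha_2,\dots$ in this order. The $i$th band rises to height $t_i$ and follows $\alpha_i$, so it passes under the earlier bands. The cores of the bands, joined by short arcs in $P$, form a link isotopic to $K$. ∎

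We can modify a two-sided component $K_j$ further. Stabilize along a small boundary-parallel arc beside $K_j$, on its left or its right. Then replace $K_j$ by its band sum with the core of the new Hopf band. Call this a *detour*.

That core is an unknot in a small ball, with page framing $\pm1$. So a detour preserves the isotopy class of the link. It changes the page framing of $K_j$ by $\pm1$, according to the sign of the Hopf band.

## 4. Filling open books by 1-handlebodies

**Proposition 2.** *Let $H$ be a 4-ball with 1-handles attached, orientable or not. Let $\Sigma_1,\dots,\Sigma_m\subset Y=\partial H$ be the belt spheres. Suppose an open book on $Y$ has $\langle e(\kappa),\Sigma_i\rangle=0$ for all $i$. Then some stabilization of it is isomorphic to the boundary open book of a Lefschetz fibration $H'\to D$, where $H'$ is a 1-handlebody.*

For orientable $H$ this follows from [GG]. In general we reduce to $S^3$ by making the open book a Murasugi sum along two parallel copies of each $\Sigma_i$.

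*Proof.* The case $m=0$ is (GG). Otherwise put $\Sigma=\bigcup\Sigma_i$, and orient it.

**Step 1. Removing closed level curves.** By general position, $\Sigma$ meets a neighborhood of $B$ in meridian discs, and $\theta|_{\Sigma\setminus B}$ is Morse with distinct critical values. We isotope $\Sigma$ so that, in addition, all critical points are saddles and no level set contains a closed curve. We use the finger moves of Ito and Kawamuro [IK, §2], and give the argument to show that it needs no orientation.

Let $\alpha$ be an embedded arc in a page, transverse to $\Sigma$, from $B$ to an interior point not on $\Sigma$. Carry it through an interval $J$ of pages in which these conditions persist. A *finger move* pushes each sheet of $\Sigma$ meeting the rectangle $\alpha\times J$ along $\alpha$ and across $B$.

On each such sheet, this creates two points of $\Sigma\cap B$ and two saddles, at levels near the ends of $J$. The level curves crossing the rectangle between these levels are cut open, and their ends run to $B$. No extrema or closed level curves are created.

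To remove an extremum, join it to $B$ by an arc in its page. Clear the arc of other sheets by a finger move. Then push a small disc around the extremum along the arc and across $B$. This replaces the extremum by two points of $\Sigma\cap B$ and one saddle.

Now assume there are no extrema. Call an arc $\alpha$ as above *good* if it crosses every simple closed curve in the level set of its page. Good arcs exist in every page, and remain good in nearby pages.

Two good arcs $\alpha,\alpha'$ in one page are joined by a chain of good arcs with consecutive members disjoint. To see this, make them transverse and consider their last intersection along $\alpha'$. Take a parallel copy of $\alpha$ on the side of the final segment of $\alpha'$, and divert it around the free end of $\alpha'$. The result is good, is disjoint from $\alpha$, and meets $\alpha'$ in one point fewer. Repeat.

By compactness, the circle of pages is divided into finitely many intervals, each carrying a family of good arcs. At each division point, interpolate by a chain. Use its members on successive very short intervals, with only consecutive intervals overlapping. We obtain disjoint rectangles of good arcs whose open intervals cover the circle. The corresponding finger moves destroy all closed level curves.

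**Step 2. A branched covering.** Fix one sphere $\Sigma_i$. Its level sets are now forests, oriented by $\theta$ and the orientation of $\Sigma_i$.

There is a function $u\colon\Sigma_i\setminus B\to\mathbb R$ with positive derivative along the level curves away from the saddles. Indeed, such a function exists near each level set, because that set is a forest. Patch these functions by a partition of unity depending only on $\theta$ and constant near the critical levels. We may take $u=\pm\log\rho$ near $B$, and $u+i\theta=\text{const}+z^2$ near each saddle. Then
$$g=e^{u+i\theta}\colon\Sigma_i\to\hat{\mathbb C}$$
is a simple branched covering, of some degree $d\ge1$. Its $2d-2$ ramification points are the saddles.

By the parametrized Morse lemma, this persists on a thin neighborhood $\Sigma_i\times[-1,1]$. We obtain a level-preserving branched covering
$$G\colon\Sigma_i\times[-1,1]\to\hat{\mathbb C}\times[-1,1],\qquad G(p,s)=(g_s(p),s).$$
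Here $\theta=\arg g_s$, and the binding is the preimage of the two axes $\{0,\infty\}\times[-1,1]$.

The branch values $v_j(s)$ form a braid missing the axes. Since $\theta$ is a submersion, $\frac{d}{ds}\arg v_j$ never vanishes. Let $\epsilon_j$ be its sign. Call a braid with these two properties *monotone*.

Take a vector field on $\Sigma_i$ directing the level curves and equal to $\pm\rho\,\partial_\rho$ near $B$. It lifts to a section of $\kappa$, equal to $\pm(\rho\,\partial_\rho-\partial_t)$ near $B$. This section vanishes only at the saddles, with index $\epsilon_j$ up to a common sign. The hypothesis therefore gives $\sum\epsilon_j=0$. So there are $d-1$ branch values of each sign.

**Step 3. Prescribing the covering at one level.** We claim that stabilizations supported near a level $s_0$ can make $g_{s_0}$ isomorphic to any simple degree $d$ covering $S^2\to\hat{\mathbb C}$ whose branch values lie in $\mathbb C^*$ and have distinct arguments. We can also prescribe which $d-1$ of them are positive.

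Compose $G$ with a level-preserving diffeomorphism of the target, equal to the identity near the ends, which carries the braid to another monotone braid. The argument of the composite defines a new open book on $Y$. An isotopy through monotone braids changes the open book only by isotopy. In particular, we may move any $v_j(s_0)$ radially, avoiding the other branch values.

Next, suppose we wish to move $v_j(s_0)$ along a short circular arc centered at $0$. Assume that one of the two closed sectors bounded by this arc, with apex $0$ or $\infty$, contains no other branch value. Let $\Delta$ be a small star-shaped neighborhood of that sector.

On a very short interval about $s_0$, replace $v_j(s)$ by a path in $\Delta$ which

* has monotone argument,
* makes one extra turn about the apex, and
* is at the desired point when $s=s_0$.

The extra turn allows this for either direction of the arc. The two strands are isotopic inside $\Delta$. So $g_{s_0}$ has changed by moving $v_j$ along the arc.

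After both strands are pushed radially toward the axis, they differ by a Markov stabilization. This lifts to a Hopf stabilization, as observed by Montesinos and Morton [MM]. Their argument is local. The page gains a branch point, hence a band. The monodromy gains the lift of a half twist exchanging the new and old branch points, which is a Dehn twist along a curve crossing the band once.

It remains to join the given covering to the desired one. By (CH), every monodromy sequence can be brought to
$$(12),(12),(23),(23),\dots,(d-1\ d),(d-1\ d).$$
The cube of each standard braid generator fixes this sequence and exchanges two adjacent branch values. Hence the two coverings, with their signs, are joined by a path of simple coverings.

After a small homotopy, this path avoids $0$ and $\infty$ and moves one branch value at a time, along radial segments and circular arcs. We may also assume that no three branch values ever lie on one ray. Subdividing gives moves of the two kinds above. The claim follows.

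**Step 4. Splitting the monodromy.** Compose $z^d$ with a Möbius map taking $0,\infty$ to $1,-1$, and perturb it to a simple covering. It has $d-1$ branch values near each of $\pm1$. The preimage of each hemisphere $\pm\operatorname{Re}\ge0$ is a disc.

Use Step 3 to install this covering at $s=-\frac12$ with the positive values near $1$. Install it at $s=\frac12$ with the negative values near $1$. Do this for every $i$, and put
$$U=\bigcup_i\Sigma_i\times[-\tfrac12,\tfrac12],\qquad V=\overline{Y\setminus U},\qquad R=U\cap V.$$
Both $V$ and the components of $U$ are punctured 3-spheres.

Each sphere of $R$ consists of two discs, on which $\cos\theta\ge0$ and $\cos\theta\le0$ respectively. At saddles in the first disc, the direction of increasing $\theta$ points into $U$. At saddles in the second, it points into $V$.

A partition of unity therefore gives a vector field $\xi$ on $Y\setminus B$ with $d\theta(\xi)=1$ which rotates the meridian discs near $B$ and otherwise behaves as follows. It crosses $R$ into $U$ where $\cos\theta>0$, and into $V$ where $\cos\theta<0$.

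Its flow identifies the half $\cos\theta\ge0$ of the open book with a product of a page and an interval. In this half, flow lines never leave $U$. So each disc of $R$ in this half is a graph over a $2d$-gon with vertices on $B$. The same holds in the other half.

Slide $R$ along the flow lines until it consists of polygons $\Pi_0$ in the page $P_0$, polygons $\Pi_\pi$ in the page $P_\pi$, and vertical walls joining their sides. This is the standard position of a Murasugi sum [Ga].

Write $P_0=A_U\cup\Pi_0\cup A_V$, where $A_U\subset U$ and $A_V\subset V$. Identify $P_0$ with $P_\pi$ by flowing $A_V$ through $[0,\pi]$, flowing $A_U$ backwards through $[\pi,2\pi]$, and extending over the polygons. Then
$$P=P_U\cup_\Pi P_V,\qquad P_U=A_U\cup\Pi,\qquad P_V=A_V\cup\Pi,\qquad \phi=\phi_V\phi_U.$$
Here $\phi_U$ is the flow over $[0,\pi]$ and is supported in $P_U$. Likewise $\phi_V$ is the flow over $[\pi,2\pi]$ and is supported in $P_V$.

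The manifold of the open book $(P_U,\phi_U)$ is $U$ together with the balls $\Pi\times[\pi,2\pi]$. It is thus a union of 3-spheres. In the same way, $(P_V,\phi_V)$ is an open book on $S^3$.

**Step 5. Filling.** By (GG), these open books have stabilizations $(P'_U,\phi'_U)$ and $(P'_V,\phi'_V)$ which bound Lefschetz fibrations on 4-balls.

Slide the feet of the new bands off the sides of $\Pi$. Since monodromies are defined up to conjugation, we may write all new twists to the right of $\phi_U$ and to the left of $\phi_V$. Then
$$(P',\phi')=(P'_U\cup_\Pi P'_V,\ \phi'_V\phi'_U)$$
is a stabilization of $(P,\phi)$. The two lists of vanishing cycles together define a Lefschetz fibration $H'\to D$ with this boundary.

To identify $H'$, write $P'\times D=(P'\times[-1,1])\times[0,1]$. Attach the two groups of 2-handles along $P'_U\times\{1\}\times[0,1]$ and $P'_V\times\{-1\}\times[0,1]$. The 3-manifold $P'\times[-1,1]$ is a regular neighborhood of the union of $P'_U\times\{1\}$, $P'_V\times\{-1\}$, and one vertical arc over each polygon.

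So $H'$ consists of the 4-balls above, joined by one 1-handle for each polygon. ∎

## 5. Caps

A *cap* is a compact 4-manifold $C$ with a pencil, assembled from three parts.

* A Lefschetz fibration $E\to D'$ with fiber $P\cup_BQ$. Here $\partial P=B$, and $\partial Q$ consists of $B$ and some *base circles*.
* The product $Q\times D$, glued to $E$ along a subbundle $Q\times\partial D$ of $E|_{\partial D}$. The complementary subbundle $T$ has fiber $P$.
* One ball for each base circle. We require that the circle sweep out a Hopf fibration $S^3\to S^2$. We fill it with a ball in $\mathbb C^2$ carrying the map $z/w$.

We also allow disjoint unions of caps. Each base point has a *complex orientation*, coming from $\mathbb C^2$.

The boundary $\partial C=T\cup(B\times D)$ is an open book with page $P$. Gluing in a Lefschetz fibration over $D$ with the same boundary open book gives a pencil on a closed manifold. If there are no base circles, it is a Lefschetz fibration.

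The next lemma glues two Hopf spheres together, as in the fiber sums of [FPZ].

**Lemma 3.** *Let $\gamma_1,\gamma_2\subset Q$ be disjoint arcs from points $b_1,b_2\in B$ to two different base circles. Transport the complex orientations of these base points along the arcs to $b_1,b_2$. Attach to $C$ the adapted 1-handle at $b_1,b_2$ across which the two orientations disagree.*

*The result, with its boundary open book, is a cap with two fewer base points. Its surface $Q'$ is diffeomorphic to $Q$ with these two base circles filled in and a band attached at $b_1,b_2$. The fiber over $\infty$ changes by adding a tube.*

*Proof.* Let $N_i\subset Q$ be a strip around $\gamma_i$, meeting $B$ in an interval $J_i$. Remove from $C$ the two base balls and the sets $N_i\times D$. What remains of the $i$th Hopf sphere is a 3-ball $\Delta_i$.

Choose an isomorphism of the two Hopf bundles, as oriented circle bundles over $S^2$, which respects the products over $D$ and matches the ends of the strips. Use it to glue $\Delta_1$ to $\Delta_2$.

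The result is a cap. Over $D'$ we have glued two boundary circles of the fiber together. Its surface $Q'$ is $Q\setminus(N_1\cup N_2)$ with two boundary arcs identified, which has the stated form. Its page is $P$ with the band $N_1\cup N_2$ added, and the monodromy is the identity on that band.

Each removed piece is a regular neighborhood of an arc with one end on $\partial C$. Pushing back along the arc undoes the removal, and carries $\Delta_i$ to a smaller concentric copy of $J_i\times D$. Gluing $\Delta_1$ to $\Delta_2$ therefore attaches a 1-handle there. The gluing is standard on $\partial\Delta_i$, hence isotopic to the standard one by Cerf's theorem. So the handle is adapted.

Finally, the map between the Hopf spheres preserves their orientations as boundaries of complex balls. The two complex orientations therefore disagree across the handle. ∎

Let $S$ be a closed connected oriented surface and let $n\ge2$. Let $C(S,n)$ be the disc bundle over $S$ with Euler number $n$, oriented as a complex line bundle. The next lemma is a local analogue of raising the degree of a pencil; compare [AK].

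**Lemma 4.** *There is an open book on $\partial C(S,n)$ with the following property. For every $k\ge1$, it is the boundary of a cap structure on $C(S,n)$ with $k^2n$ base points, all having the given orientation. The fiber over $\infty$ has class $k[S]$. Moreover:*

* *for $k=1$, $\langle e(\kappa),S\rangle=\chi(S)-n$;*
* *for $k\ge2$, $Q$ is connected and there are at least $3(k-1)^2$ critical points.*

*Proof.* Choose a simple branched covering $\pi\colon S\to\mathbb{CP}^1$ of degree $n$, and give $S$ the induced complex structure. Let $(x,y)$ be affine coordinates on $\mathbb{CP}^2$, with origin $o$. Projection from $o$ identifies $\mathbb{CP}^2\setminus o$ with $\mathcal O(1)$. So $L=\pi^*\mathcal O(1)$ has a degree $n$ branched covering
$$\Phi\colon L\to\mathbb{CP}^2\setminus o.$$
It is simply branched along finitely many lines through $o$. We arrange that $x=0$ is not one of them.

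For small $\delta>0$ put
$$D=\{|x|\le\delta\},\qquad C=\Phi^{-1}\bigl(\mathbb{CP}^2\setminus\{|x|<\delta,\ |y|<1\}\bigr).$$
Then $C\cong C(S,n)$. The branch lines are transverse to the fibers of $x$ and miss the face $|y|=1$ of the deleted bidisc. Hence $x\circ\Phi$ makes $C$ a cap with $n$ base points and no critical points. Up to diffeomorphism, $C$ and its boundary open book do not depend on the small number $\delta$.

This is the case $k=1$. Subtracting the first Chern class of the pullback of $TS^2$ from that of $TC$ gives
$$\langle e(\kappa),S\rangle=(\chi(S)+n)-2n.$$

For $k\ge2$, choose polynomials $p,q$ of degree $k$, with $p(o)=0$, whose coefficients are very close to those of $x$ and $1$. We impose three conditions.

* The function $h=p/q$ is a Lefschetz pencil on $\mathbb{CP}^2$, with no base point or critical point on a branch line.
* The restriction of $h$ to each branch line has only nondegenerate critical points.
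* The projective curve $\Gamma=\{p=0\}$ is smooth and transverse to the branch lines.

Each holds on a nonempty Zariski open set of pairs with $p(o)=0$, so this choice is possible.

Then $h\circ\Phi$ is a Lefschetz pencil with $k^2n$ base points. Only the ramification points need checking. There $\Phi(s,t)=(s^2,t)$ in local coordinates $(v,t)$ on the target. A critical point on $s=0$ has $h_t=0$, and hence $h_v\ne0$ and $h_{tt}\ne0$. Its quadratic part $h_vs^2+\frac12h_{tt}t^2$ is nondegenerate.

On the bidisc of radius $3$, $h$ is $C^1$-close to $x$. Use a cutoff function to form a map $h'$ which equals $x$ on the bidisc of radius $2$, equals $h$ outside that of radius $3$, and is $C^1$-close to $x$ in between. The preimage of the intermediate region is compact, and $x\circ\Phi$ is a submersion there. So the cutoff creates no critical points.

The value $0$ is regular for $h'\circ\Phi$. Choose $\delta$ so small that $D$ contains no critical value. Then $h'\circ\Phi$ makes $C$ a cap with the same boundary open book as before. Its fiber over $\infty$ is $\Phi^{-1}\{q=0\}$, of class $k[S]$. It has critical points above the $3(k-1)^2$ critical points of $h$.

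It remains to show that $Q$ is connected. Projection from $o$ makes $\Gamma$ a connected branched cover of $\mathbb{CP}^1$, of degree $k-1$. By the third condition, its branch values are disjoint from those of $\pi$. The fiber product $\Gamma\times_{\mathbb{CP}^1}S$ is therefore connected. Indeed, each meridian acts on only one factor, so the monodromy group is a product of two transitive groups.

Inside the large bidisc, both $\Gamma$ and $\{h'=0\}$ are discs through $o$ which are $C^1$-close to the $y$-axis. They meet the branch lines only at $o$. Thus $Q$ is diffeomorphic to the fiber product with finitely many disjoint discs removed. ∎

## 6. Proof of existence

Assume condition (3) of Theorem A, and fix the class $a$.

### Step 1. Choosing surfaces

An orientable surface $S\subset X$ with oriented normal bundle has a Thom class $u_S\in H^2(X;\mathbb Z)$. If $S$ is connected and its normal bundle is nontrivial, orient $S$ so that the Euler number $n$ is positive. This identifies a tubular neighborhood with $C(S,n)$. For $c\in H^2(X;\mathbb Z^w)$, write $c(S)=\langle c\,u_S,[X]\rangle$.

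*Suppose $X$ is oriented.* Choose $y$ with $a\cdot y>0$, and put $b=2(a\cdot y)y-(y\cdot y)a$. Then $b\cdot b=0$ and $a\cdot b>0$. The classes $a\pm b$ are orthogonal and have squares $\pm n$, where $n=2a\cdot b$.

Represent them by connected surfaces $S_\pm$. Make these disjoint by tubing $S_+$ along arcs in $S_-$ joining intersections of opposite sign. The complex orientation of the neighborhood of $S_+$ is that of $X$. For $S_-$ it is the opposite one. The two Thom classes are linearly independent and have sum $2a$.

*Suppose $X$ is nonorientable.* Let $\tilde X$ be the orientation cover, $\tau$ its deck involution, and $\tilde a$ the pullback of $a$. Choose $y\in H^2(\tilde X;\mathbb Z)$ with $\tilde a\cdot y>0$, and put $x=\tilde a+y-\tau^*y$. Since $\tau$ reverses orientation,
$$x\cdot x=4\,\tilde a\cdot y>0.$$
The transfer of $x$ to $X$ is $2a$.

Represent $x$ by a connected surface transverse to its image under $\tau$. Take two nearby copies and resolve their intersections. This gives a connected surface $\tilde S$ dual to $2x$, for which $\tilde S\cap\tau\tilde S$ consists of an even number of $\tau$-orbits. The two points of each orbit have opposite signs.

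Choose two intersection points of opposite signs from different orbits. Tube $\tilde S$ along an arc in $\tau\tilde S$ which joins them and avoids the other intersections. This removes both orbits. After repeating, $\tilde S$ projects to an embedded surface $S\subset X$. It has $u_S=4a$ and even Euler number $n=4x\cdot x>0$.

*In both cases*, choose a lift $c$ of $w_2(X)$. By Poincaré duality, some class in $H^2(X;\mathbb Z^w)$ is positive on each of our one or two surfaces. Subtracting a large even multiple of it, we may assume $c(S)\le\chi(S)-n$ for each surface $S$.

The two sides are congruent mod 2. So we can add trivial handles to the surfaces until
$$c(S)=\chi(S)-n.\tag{6.1}$$
Let $C_0$ be the union of their tubular neighborhoods, with the boundary open book of Lemma 4.

### Step 2. Making the handles adapted

Choose a handle decomposition of $X$ relative to $C_0$, with no 0-handles and one 4-handle. If $X$ is oriented, let the first 1-handle join the two components of $C_0$. If $X$ is nonorientable, let the first 1-handle reverse orientation.

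Let $M_1$ be $C_0$ with the 1-handles, and let $M$ be $M_1$ with the 2-handles. The rest of $X$ is a 1-handlebody $H$.

Make the 1-handles adapted. By Lemma 1, after stabilizing we may put the attaching circles $K_j$ of the 2-handles on a page. They are two-sided there, because they are framed. Use detours to make their framings $\pm1$ relative to the page.

Stabilizations only add cancelling pairs. So $M$ is now built from $C_0$ by adapted handles.

### Step 3. Correcting the Euler class

Give $C_0$ the cap structure with $k=1$. On the rest of $M$, use the extension of (3.1) over the adapted handles. Near $\partial C_0$ both maps have the form (3.1), with $t$ increasing away from $\partial C_0$ on each side. They combine to a continuous map to $S^2$, defined off the base points. Let $\lambda$ be the pullback of $TS^2$.

Glue the two kernels by the reflection in $\partial C_0$. This gives a plane bundle $\kappa$ on $M$ minus a finite set. On $\partial M$ it is the plane bundle of the boundary open book.

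The sum $\kappa\oplus\lambda$ is $TM$, cut along $\partial C_0$ and reglued by $-1$ on the normal line. A trivial line bundle reglued by $-1$ is still trivial, since $\partial C_0$ separates. Also, $-I$ is homotopic to $I$ in $SO(2)$. Hence, as for folded tangent bundles [CGW],
$$\kappa\oplus\lambda\oplus\mathbb R\cong TM\oplus\mathbb R,$$
by an isomorphism which is the standard one over $C_0$. So $e(\kappa)\in H^2(M;\mathbb Z^w)$ lifts $w_2(M)$, and
$$e(\kappa)-c|_M=2z$$
for some class $z$.

By (6.1) and Lemma 4, $2z$ vanishes on $C_0$. The group $H^2(M_1;\mathbb Z^w)\cong H^2(C_0;\mathbb Z)$ is torsion free, so $z$ vanishes on $M_1$. Thus $z$ is an integer combination of the classes $\eta_j$ of the cochains dual to the 2-handles on the $K_j$.

By §3, the extension of $\kappa$ over the $j$th handle is determined by the tangent field of $K_j$. Consider a detour of $K_j$. The old curve, the new curve and the core of the new Hopf band bound a pair of pants in the page. The tangent field of that core extends without zeros over the cancelling 2-handle. The pair of pants has Euler characteristic $-1$.

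So the tangent fields of the old and new curves differ by one turn. The direction of this turn depends only on the side of $K_j$ on which the pants lie, and it is opposite for the two sides.

Two detours on the same side, with Hopf bands of opposite signs, therefore preserve the framing and change $e(\kappa)$ by $\pm2\eta_j$. Both signs occur. (This is the rotation number adjustment of [EF].) After finitely many such changes,
$$e(\kappa)=c|_M.$$

### Step 4. The convex piece

The belt spheres of $H$ bound balls in $X$. So $c$, and hence $e(\kappa)$, vanishes on them. By Proposition 2, after adding cancelling pairs of adapted handles to $M$, the open book on $\partial M$ bounds a Lefschetz fibration on a 1-handlebody $H'$. This remains true after any number of further stabilizations. By (LP), $M\cup H'$ is diffeomorphic to $X$ relative to $M$.

Adapted 2-handles are attached away from the binding, so we may attach all the 1-handles first. Turn all the adapted 2-handles upside down and attach them to $H'$. Their duals are adapted, so the Lefschetz fibration on $H'$ extends over them. We have proved:

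> For every sufficiently large $N$, there is a decomposition $X=C_1\cup W$. Here $C_1$ is $C_0$ with exactly $N$ adapted 1-handles, the first being as in Step 2, and $W\to D$ is a Lefschetz fibration inducing the open book of $\partial C_1$.

This statement involves only $C_0$ and its boundary open book. In particular, the lower bound for $N$ is independent of the integer $k$ chosen next.

### Step 5. The concave piece

Give $C_0$ the cap structure of Lemma 4 with $k$ large. We attach the $N$ 1-handles one at a time by Lemma 3.

*Suppose $X$ is oriented.* Take $N=k^2n$. There are $N$ base points whose complex orientation is that of $X$, and $N$ with the opposite orientation. Every 1-handle respects the orientation of $X$, so it requires one base point of each kind.

The first handle has one foot on each component of $C_0$. The surface $Q$ of each component is connected, so the required arcs exist. From then on $Q$ is connected, and arcs exist for every later handle.

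*Suppose $X$ is nonorientable.* Take $N=k^2n/2$. All base points have the same orientation in $C_0$, so any two of them give the first, orientation-reversing, 1-handle. From then on $Q$ is connected and nonorientable.

For each later handle, choose two unused base circles and choose $\gamma_1$ arbitrarily. The complement of $\gamma_1$ in $Q$ is still connected and nonorientable. So $\gamma_2$ can be chosen to transport the complex orientation to either local orientation at its foot. We choose the one that the handle requires.

In both cases $C_1$ becomes a cap with no base points. Gluing in $W$ gives a Lefschetz fibration $f\colon X\to S^2$ with connected fiber $F=P\cup Q$.

The fiber over $\infty$ is obtained from that of $C_0$ by adding tubes, which does not change its class. Hence $f^*[S^2]$ is $k$ times the sum of the Thom classes. This is $2ka$ in the oriented case and $4ka$ in the nonorientable case, which proves the last assertion of Theorem A.

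Finally, $f$ has $\chi(X)-2\chi(F)$ critical points, and this number is at least $3(k-1)^2$. So the genus of $F$ tends to infinity with $k$. This proves (3)⇒(2) and completes the proof of Theorem A. ∎
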